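\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\botimes{\mathbin{\bar{\otimes}}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\hgt}{\operatorname{ht}}

\begin{document}
\title{W$^*$-superrigid HNN extensions of amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the von Neumann algebra of a suitable HNN extension of an amenable group determines the group. In particular, the Baumslag--Gersten one-relator groups are W$^*$-superrigid. The main tool is a Bass--Serre rigidity theorem for amenable vertex groups.
\end{abstract}
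\maketitle

\section{Introduction}

When von Neumann algebras are glued along a graph, one wants to know what the result remembers about its vertex and edge algebras. The Kurosh and Bass--Serre type theorems of Ozawa \cite{Oz}, Ioana--Peterson--Popa \cite{IPP}, Peterson \cite{Pe}, Chifan--Houdayer \cite{CH} and Houdayer--Ueda \cite{HU} answer this for various non-amenable vertex algebras. Amenable ones tend to be forgotten. All amenable icc groups have the same factor \cite{Co}, and the free products of two or more copies of that factor are free group factors \cite{Dy}, which have recently been announced to be all isomorphic \cite{OAI}. Ueda \cite{Ue} showed that amenable free components are nevertheless remembered by isomorphisms that preserve weakly mixing free product states, or that commute with weakly mixing free product actions. The associated crossed products are amalgams of amenable algebras, and his hypotheses prescribe the position of the edge algebra in advance. We show that, in the tracial setting, enough branching determines this position automatically, and that the algebra can then remember the entire group.

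\medskip
Let $V=A\rtimes T$ be a countable amenable icc group, $C$ a subgroup of $A$ and $\phi:C\to T$ an isomorphism. Consider the HNN extension
$$
\Gamma:=\langle V,s\mid scs^{-1}=\phi(c),\ c\in C\rangle ,
$$
and denote by $D$ the centralizer of $C$ in $V$. We assume the following.
\begin{itemize}
\item[(a)] Each $x\in A\setminus\{1\}$ commutes with only finitely many elements of $T$.
\item[(b)] Each element of $A$ is $T$-conjugate to an element of $C$. There is $c_0\in C$ of infinite order such that, for each $t\in T$, at least one of $tc_0t^{-1}$ and $t^{-1}c_0t$ lies in $C$.
\item[(c)] $C$ has infinite index in its normalizer in $V$. Each element of $V$ that commutes with a finite index subgroup of $C$ lies in $D$.
\end{itemize}
We write $u_g$ and $v_\lambda$ for the canonical unitaries of $L(\Gamma)$ and of another group algebra $L(\Lambda)$. Each unitary $y\in L(D)$ defines a \emph{twist} $\Theta_y\in\mathrm{Aut}(L(\Gamma))$, which fixes $L(V)$ pointwise and sends $u_s$ to $u_sy$ (Lemma \ref{L10}).

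\begin{theorem}\label{T1}
Let $\Gamma$ be as above and let $\Lambda$ be any group. If $\Phi:L(\Gamma)\to L(\Lambda)$ is a $*$-isomorphism, then $\Lambda\cong\Gamma$. More precisely, there are a group isomorphism $\delta:\Gamma\to\Lambda$, a character $\chi:\Gamma\to\mathbb{T}$ and unitaries $y\in L(D)$, $w\in L(\Lambda)$ such that
$$
\Phi(\Theta_y(u_g))=\chi(g)\,w\,v_{\delta(g)}w^*,\qquad g\in\Gamma .
$$
Moreover, $L(\Gamma)$ is a type II$_1$ factor with trivial fundamental group.
\end{theorem}

A group is called W$^*$-superrigid if it is determined by its von Neumann algebra among all groups.

\begin{corollary}\label{C2}
{\rm(1)} For every integer $q\geq2$, the Baumslag--Gersten group
$$
\mathrm{BG}_q:=\langle a,s\mid (sas^{-1})\,a\,(sas^{-1})^{-1}=a^q\rangle
$$
is W$^*$-superrigid. The factors $L(\mathrm{BG}_q)$ are pairwise non-isomorphic and have trivial fundamental group.

{\rm(2)} Every countable amenable group embeds into the vertex group $V$ of some $\Gamma$ as in Theorem \ref{T1} with $D=\{1\}$. In particular, there are continuum many W$^*$-superrigid HNN extensions of amenable groups.
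\end{corollary}

The first W$^*$-superrigid groups were found by Ioana--Popa--Vaes \cite{IPV}; further examples include those of \cite{BV,CI,CIOS}. These works draw their rigidity from property (T) or from commuting non-amenable subgroups, and $\Gamma$ offers neither. To our knowledge no one-relator group was known to be W$^*$-superrigid. The closest earlier result on such groups is the partial classification of Baumslag--Solitar group factors by Meesschaert--Vaes \cite{MV}.

\medskip
The proof has three steps. The first, Theorem \ref{T3}, locates the edge algebra by using that $C$ lies in infinitely many amenable subgroups in free position. The idea of recognizing vertex groups from the way amenable subobjects intersect is due to Horbez--Huang \cite{HH} in measured group theory, where it rests on Adams's barycenter argument \cite{Ad}. We replace measures on the boundary by invariant states on a boundary algebra, following Boutonnet--Carderi \cite{BC}. In place of barycenters, which are not available for states, we use an inequality (Lemma \ref{L5}) derived from the Cotlar identity of Mei--Ricard \cite{MR}, in the geometric form of Gonz\'alez-P\'erez--Parcet--Xia \cite{GPX}. The second step, Lemma \ref{L8}, shows that the elements of $V$ are concentrated on boundedly many Fourier coefficients after the comultiplication of \cite{IPV} is applied. Its prototype is a mixing argument of Neshveyev--St{\o}rmer \cite{NS}. The third step, Lemma \ref{L9}, is a version for amenable groups of the height theorems \cite[Theorem 3.1]{IPV} and \cite[Theorem 4.1]{KV}, with no hypothesis on centralizers in $\Lambda$.

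\medskip
Traces are normalized, $\langle x,y\rangle=\tau(y^*x)$, and $\|\cdot\|$ is the operator norm. For $Z\subseteq\Gamma$ and a tracial von Neumann algebra $N$, we denote by $P_Z$ the projection of $L^2(N\botimes L(\Gamma))$ onto $L^2(N)\otimes\ell^2(Z)$. If $Z$ is a coset of a subgroup, then $P_Z$ is a contraction for the operator norm. Hence $P_Z$ is bounded for that norm whenever $Z$ is a finite union of cosets. We refer to \cite{Se} for Bass--Serre theory and to \cite{Ha} for standard forms.

\section{A branching criterion for Popa's intertwining}

In this section $\Gamma$ is any countable group acting without inversions on a countable tree with at least one edge, and \emph{all vertex stabilizers are amenable}. Fix a vertex $o$ and a tracial von Neumann algebra $N$, and put $\M:=N\botimes L(\Gamma)$. A subset of $\Gamma$ is \emph{small} if it is a finite union of sets $g\Gamma_eg'$, where $\Gamma_e$ is an edge stabilizer. A bounded set $\mathcal{V}\subset\M$ is \emph{tight} if for every $\varepsilon>0$ there is a small $Z$ with $\|x-P_Zx\|_2\leq\varepsilon$ for all $x\in\mathcal{V}$.

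We use Popa's criterion \cite[section 2]{Po} in the following form \cite[Lemma 2.5 and Proposition 2.6]{Va}. Let $p\in\M$ be a projection and let $B\subseteq p\M p$ be generated by a group $\mathcal{G}$ of unitaries. If the unit ball of $B$ is tight, then $B\preceq_\M N\botimes L(\Gamma_e)$ for some edge $e$. If it is not tight, then there are a non-zero projection $z\in B'\cap p\M p$ and a net $w_i$ in $\mathcal{G}$ with $\|P_Z(w_iz)\|_2\to0$ for every small $Z$.

Let $G$ be a countable group. Call a subgroup $\Sigma\leq G$ \emph{branching} if there are $h_1,h_2,\ldots\in G$ that freely generate a free group and such that each $\langle\Sigma,h_j\rangle$ is amenable. Call a homomorphism $\pi:G\to\mathcal{U}(p\M p)$, $p\neq0$, \emph{coarse over $N$} if $pL^2(\M)$, with $G$ acting on the left and $N$ on the right, embeds into a multiple of $\ell^2(G)\otimes L^2(N)$.

\begin{theorem}\label{T3}
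If $\Sigma\leq G$ is branching and $\pi:G\to\mathcal{U}(p\M p)$ is coarse over $N$, then the unit ball of $\pi(\Sigma)''$ is tight.
\end{theorem}

Let $X$ be the set of vertices and ends of the tree. Each edge cuts $X$ into two \emph{halves}, and the halves generate a compact metrizable topology. Two halves are nested, disjoint, or cover $X$. So their indicator functions span a dense unital $*$-subalgebra of $C(X)$. A \emph{covariant module} is a Hilbert space with a normal representation of $\M$ and a unital representation of $C(X)$ that commutes with $N$ and satisfies $u_gfu_g^*=f(g^{-1}\,\cdot\,)$. The basic example is $L^2(\M)$, where $f$ multiplies $nu_g$ by $f(go)$.

The first lemma provides the spectral gap. Its proof uses the familiar factorization of the kernel $r^{d(v,v')}$ along geodesics (cf.\ \cite{PS}).

\begin{lemma}\label{L4}
Let $\pi$ be coarse over $N$. Let $\Hh$ be a covariant module and $\rho$ a unitary representation of $G$ on $\Hh$ commuting with $\M$ and $C(X)$. Then the representation $U(g):=\pi(g)\rho(g)$ on $p\Hh$ is weakly contained in the regular one. Consequently, if $h_1,\dots,h_n\in G$ freely generate a free group and $\Pi_j$ is the projection onto the fixed vectors of $U(h_j)$, then
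$$
\Big\|\sum_{j=1}^nU(h_j)\Big\|\leq2\sqrt n,\qquad\Big\|\sum_{j=1}^n\Pi_j\Big\|\leq2\sqrt n .
$$
\end{lemma}
\begin{proof}
For a unitary representation $\sigma$ of $\Gamma$ on $\mathcal{K}$, let $nu_\gamma$ act on $\Hh\otimes\mathcal{K}$ by $nu_\gamma\otimes\sigma(\gamma)$. By Fell absorption this is a normal representation of $\M$. Together with $\rho\otimes1$ it gives a representation $U_\sigma$ of $G$ on $p(\Hh\otimes\mathcal{K})$.

If $\sigma$ is the regular representation, then $u_\gamma\otimes\xi\mapsto u_\gamma\xi\otimes\delta_\gamma$ identifies $L^2(\M)\otimes_N\Hh$ with $\Hh\otimes\ell^2(\Gamma)$. By coarseness $U_\sigma$ embeds into a multiple of $\ell^2(G)\otimes\Hh$, hence into a multiple of the regular representation of $G$. For general $\sigma$, the coefficient of $U_\sigma$ at $p(\xi\otimes\eta)$ is
\begin{equation}\label{Eq1}
g\mapsto\langle m_\psi(\pi(g))\rho(g)\xi,\xi\rangle ,
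\end{equation}
where $m_\psi$ is the Fourier multiplier of $\psi(\gamma)=\langle\sigma(\gamma)\eta,\eta\rangle$. If positive definite functions $\psi_i$ converge pointwise to $\psi$, then $m_{\psi_i}(x)\to m_\psi(x)$ strongly for all $x\in\M$. So $U_\sigma$ is weakly contained in the regular representation whenever $\sigma$ is. From now on, $\sigma$ is the representation on $\ell^2$ of the vertex set, to which this applies because the stabilizers are amenable.

Fix $0<r<1$. For a vertex $v$ and $\zeta\in X$, let $v=v_0,v_1,\ldots$ be the geodesic from $v$ to $\zeta$, of length $l\leq\infty$. Define the unit vector
$$
w(v,\zeta):=\sqrt{1-r^2}\sum_{0\leq i<l}r^i\delta_{v_i}+r^l\delta_\zeta ,
$$
omitting the last term if $l=\infty$. If the geodesics from $v$ and $v'$ to $\zeta$ meet first at $m$, then $w(v,\zeta)$ is $r^{d(v,m)}w(m,\zeta)$ plus a vector supported on $[v,m)$. Hence $\langle w(v,\zeta),w(v',\zeta)\rangle=r^{d(v,v')}$. The coordinates of $w(v,\cdot)$ are Borel functions on $X$, so they define an isometry $W_v:\Hh\to\Hh\otimes\mathcal{K}$. It commutes with $N$ and $\rho$, and
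$$
W_v^*W_{v'}=r^{d(v,v')},\qquad(u_\gamma\otimes\sigma(\gamma))W_o=W_{\gamma o}u_\gamma .
$$
Therefore $W_o^*xW_o=m_\psi(x)$ for $x\in\M$, with $\psi(\gamma)=r^{d(o,\gamma o)}$. For this $\psi$, the function \eqref{Eq1} is thus the coefficient of $U_\sigma$ at $pW_o\xi$. Letting $r\to1$ shows that $U$ is weakly contained in $U_\sigma$.

The first inequality now follows from the norm of a sum of free generators in the regular representation \cite{AO}. It applies equally to $h_1^i,\dots,h_n^i$ for each $i\geq1$. Averaging over $i$ gives the second inequality, by the mean ergodic theorem.
\end{proof}

Let $\A_0\subset B(L^2(\M))$ be the linear span of the operators $nu_gf$, with $n\in N$, $g\in\Gamma$ and $f$ the indicator function of a half. It is a unital $*$-algebra. We write $a\cdot x$ for its action on $L^2(\M)$, and $x\cdot b:=(b^*\cdot x^*)^*$ for the corresponding right action. Part (1) of the next lemma is a form of the $L^4$-bound of \cite{MR,GPX}. Part (2) says that a product $xy$ begins as $x$ does, provided that the end of $x$ and the beginning of $y$ can be separated by some $b$.

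\begin{lemma}\label{L5}
{\rm(1)} For $b\in\A_0$ there is a constant $K_b$ with $\|b\cdot y\|_4\leq K_b\|y\|$ for all $y\in\M$.

{\rm(2)} For $a,b\in\A_0$ there are a small set $Z$ and a constant $K$ such that, for all contractions $x,y\in\M$,
$$
\big|\langle a\cdot(xy),xy\rangle-\langle(a\cdot x)y,xy\rangle\big|\leq2\|a\|\big(\|y-b\cdot y\|_2+\|x\cdot b\|_2\big)+K\|P_Zx\|_2 .
$$
\end{lemma}
\begin{proof}
For finitely supported $x\in\M$ and $y\in L^2(\M)$, put $\partial_a(x,y):=a\cdot(xy)-(a\cdot x)y$. We claim that there is a small $Z$, depending on $a$ and $b$, with
\begin{equation}\label{Eq2}
\partial_a(x,b\cdot y)=\partial_a(x\cdot b,y)\qquad\text{whenever }P_Zx=0 .
\end{equation}
Since $\partial_{nu_gf}=nu_g\partial_f$, we may assume that $a=f$ and $b=nu_kf'$, where $f,f'$ are indicators of halves defined by edges $e,e'$. Choose finite subtrees $F$ containing $o,e$ and $F'$ containing $o,k^{-1}o,e'$. Let $Z$ be the set of $g$ such that $gkF'$ and $F$ share an edge. This set is small.

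Take $x=n'u_g$ with $g\notin Z$ and $y=n''u_l$, and put $\gamma=gk$, $\zeta=lo$. The two sides of \eqref{Eq2} are $xnu_ky$ multiplied by
$$
\big(f(\gamma\zeta)-f(go)\big)f'(\zeta)\qquad\text{and}\qquad\big(f(\gamma\zeta)-f(\gamma o)\big)f'(\gamma^{-1}o),
$$
respectively. We have $f(go)=f(\gamma o)$, because $[go,\gamma o]\subseteq\gamma F'$ does not contain $e$. So it remains to check the Cotlar identity
$$
\big(f(\gamma\zeta)-f(\gamma o)\big)\big(f'(\zeta)-f'(\gamma^{-1}o)\big)=0 .
$$
If the first factor is non-zero, then $\gamma^{-1}e$ separates $\zeta$ from $o$, hence from $F'$, hence from $e'$. If the second is non-zero, then $e'$ separates $\zeta$ from $\gamma^{-1}o$, hence from $\gamma^{-1}F$, hence from $\gamma^{-1}e$. These cannot both happen in a tree, and \eqref{Eq2} follows.

(1) It suffices to treat $b=f$. Moving $o$ to an adjacent vertex changes the operator $f$ by $0$ or $\pm P_Y$ with $Y$ a coset of a subgroup. So we may assume that $o$ is an endpoint of $e$. Then \eqref{Eq2} holds for $a=b=f$ with $Z=\Gamma_e$. For finitely supported $x$ with $P_{\Gamma_e}x=0$ it gives
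$$
\langle x(f\cdot y),f\cdot y\rangle=\langle(f\cdot x)(f\cdot y),y\rangle+\langle\partial_f(x\cdot f,y),y\rangle ,
$$
which has modulus at most $3\|x\|_2\|y\|^2$. If $x$ is supported on $\Gamma_e$, then it commutes with $f$, and the left-hand side equals $\langle xy,f\cdot y\rangle$. Altogether $\|(f\cdot y)(f\cdot y)^*\|_2\leq4\|y\|^2$.

(2) For a contraction $z\in\M$ put $\beta(x,y):=\langle xy,a^*\cdot z\rangle-\langle(a\cdot x)y,z\rangle$. By H\"older's inequality and (1), $|\beta(x,y)|$ is bounded by each of
$$
2\|a\|\,\|x\|\,\|y\|_2,\qquad2\|a\|\,\|x\|_2\|y\|,\qquad(K_{a^*}+\|a\|)\|x\|_2\|y\|_4 .
$$
So for a contraction $y$, the functional $x\mapsto\beta(x,b\cdot y)-\beta(x\cdot b,y)$ is bounded on $L^2(\M)$ by a constant $K$ independent of $y$ and $z$. By \eqref{Eq2} it vanishes on the kernel of $P_Z$. Hence
$$
|\beta(x,y)|\leq|\beta(x,y-b\cdot y)|+|\beta(x\cdot b,y)|+K\|P_Zx\|_2 .
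$$
Take $z=xy$ and apply the first two bounds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Suppose not. Then there are a non-zero projection $z\in\pi(\Sigma)'\cap p\M p$ and a net $\sigma_i\in\Sigma$ such that $x_i:=z\pi(\sigma_i)$ satisfies $\|P_Zx_i\|_2\to0$ for every small $Z$. Let $\A$ be the C$^*$-algebra generated by $\M$ and $C(X)$ on $L^2(\M)$, and let $m_j$ be a left invariant mean on $\langle\Sigma,h_j\rangle$. After passing to a subnet, define positive functionals on $\A$ by
$$
\mu(a):=\lim_i\langle a\cdot x_i,x_i\rangle,\quad\mu'(a):=\lim_i\langle a\cdot x_i^*,x_i^*\rangle,\quad\omega_j(a):=\int\langle a\cdot\pi(g),\pi(g)\rangle\,dm_j(g),
$$
and put $\nu:=\mu+\mu'$. All of them vanish at $1-p$. Each $\omega_j$ is invariant under $\mathrm{Ad}\,\pi(h_j)$ and restricts to $\tau(p\,\cdot\,)$ on $\M$.

\medskip
The first step is to show that for every $\delta>0$ there are $j$ and $b\in\A_0$ with
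\begin{equation}\label{Eq3}
0\leq b\leq1,\qquad\omega_j(1-b)+\nu(b)\leq\delta .
\end{equation}
Let $\omega$ be $\nu$ or some $\omega_j$, with GNS vector $\xi$. Lemma \ref{L5}(1) gives $|\omega(b^*xb)|\leq2K_b^2\|x\|_2$ for $x\in\M$ and $b\in\A_0$. Approximating $x$ boundedly by finitely supported elements, we see that the closure of $\A_0\xi$ is $\M$-invariant. So it is the whole GNS space, and $\M$ acts normally on it.

Let $\mathcal{N}$ be the von Neumann algebra generated by $\A$ in the direct sum of the identity representation and these GNS representations. Then $\M\subseteq\mathcal{N}$ normally, $\A_0$ is weakly dense in $\mathcal{N}$, and $\nu$ and the $\omega_j$ are normal on $\mathcal{N}$. Let $\zeta$ and $\eta_j$ be their vectors in the positive cone of $L^2(\mathcal{N})$. Apply Lemma \ref{L4} to $\Hh=JpJL^2(\mathcal{N})$ and $\rho(g)=J\pi(g)J$. The vector $\eta_j$ is fixed by $U(h_j)$, so
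$$
\sum_{j=1}^n\langle\eta_j,\zeta\rangle^2\leq\sum_{j=1}^n\langle\Pi_j\zeta,\zeta\rangle\leq4\sqrt n .
$$
Choose $j$ with $\langle\eta_j,\zeta\rangle<\delta$, and let $q\in\mathcal{N}$ be the support of the positive part of $\omega_j-\nu$. The Powers--St{\o}rmer inequality $\|\eta_j-\zeta\|^2\leq\|\omega_j-\nu\|$ then reads $\omega_j(1-q)+\nu(q)\leq\langle\eta_j,\zeta\rangle$. Kaplansky's density theorem yields \eqref{Eq3}.

\medskip
The second step is to contradict \eqref{Eq3}. Apply Lemma \ref{L5}(2) with $a=b$, $x=x_i$ and $y=\pi(g)$, where $g\in\langle\Sigma,h_j\rangle$. Here $xy=z\pi(\sigma_ig)$ and $\langle(b\cdot x)y,xy\rangle=\langle b\cdot x_i,x_i\rangle$. Average over $g$ using the invariance of $m_j$, and then take the limit in $i$. We obtain
$$
|\omega_j(zbz)-\mu(b)|\leq2\omega_j((1-b)^2)^{1/2}+2\mu'(b^2)^{1/2}\leq4\sqrt\delta .
$$
Thus $\omega_j(zbz)\leq\delta+4\sqrt\delta$. By the Cauchy--Schwarz inequality,
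$$
\tau(z)=\omega_j(bz)+\omega_j((1-b)z)\leq(\delta+4\sqrt\delta)^{1/2}+\sqrt\delta .
$$
Since $\delta$ is arbitrary, $z=0$, a contradiction.
\end{proof}

\begin{remark}\label{R6}
We shall need two further estimates for a homomorphism $\pi$ that is coarse over $N$. Let $x,y\in\M$.
\begin{itemize}
\item[(1)] $\|E_N(x\pi(g)y)\|_2\to0$ as $g\to\infty$ in $G$.
\item[(2)] If $h_1,\dots,h_n\in G$ freely generate a free group, then
$$
\sum_{j=1}^n\|E_{N\botimes L(\Gamma_o)}(x\pi(h_j)y)\|_2^2\leq2\sqrt n\,\|x\|^2\|y\|^2 .
$$
\end{itemize}
\end{remark}
\begin{proof}
For $B\subseteq\M$, the function $g\mapsto\|E_B(x\pi(g)y)\|_2^2$ is the coefficient of the conjugation representation on $pL^2\langle\M,e_B\rangle p$ between the vectors $pye_By^*p$ and $px^*e_Bxp$. If $B=N$, this space is $pL^2(\M)\otimes_NL^2(\M)p$, which embeds into a multiple of the regular representation. This gives (1). If $B=N\botimes L(\Gamma_o)$, then $C(X)$ commutes with the right action of $B$. So $L^2\langle\M,e_B\rangle p$ is a covariant module, and Lemma \ref{L4} gives (2).
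\end{proof}

\section{Proof of Theorem \ref{T1}}

We return to the HNN extension $\Gamma$ of the introduction. Its Bass--Serre tree has vertex set $\Gamma/V$ and edge set $\Gamma/C$, and the edge $gC$ goes from $gV$ to $gs^{-1}V$. Put $o:=V$. The first lemma collects the group theory that we need.

\begin{lemma}\label{L7}
{\rm(1)} $A\cap gAg^{-1}$ is finite for every $g\in\Gamma\setminus V$.

{\rm(2)} An element of $\Gamma$ that commutes with a finite index subgroup of $C$ lies in $D$. Every non-trivial element of $\Gamma$ has infinitely many $V$-conjugates.

{\rm(3)} $C$ is branching in $\Gamma$. The elements $h_j$ can be chosen together with conjugates $C_j$ of $C$ so that, for each $c\in C$, at least one of $ch_jc^{-1}$ and $c^{-1}h_jc$ lies in $C_j$.

{\rm(4)} Let $g\in\Gamma\setminus V$ and $f,f'\in\Gamma$. The map $(c,c')\mapsto cgc'^{-1}$ on $C\times C$ has fibers of bounded size. Let $S$ be the preimage of $fCf'$ under this map. Then the projection of $S$ to the first coordinate has either finite image or fibers of bounded size.
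\end{lemma}
\begin{proof}
(1) The edges ending at $o$ are the $vsC$ with $vT\in V/T$, and their stabilizers are the groups $vTv^{-1}$. For $x\in A$, the intersection $T\cap xTx^{-1}$ is the centralizer of $x$ in $T$. So by (a), two distinct edges with the same terminal vertex have a finite common stabilizer. Also, no non-trivial element of $A$ fixes an edge ending at $o$. The group $A\cap gAg^{-1}$ fixes the geodesic $[o,go]$. If it is non-trivial, then the first edge of this geodesic points away from $o$ and the last one points away from $go$. Two consecutive edges then have the same terminal vertex, so the group is finite.

(2) An element that commutes with a finite index subgroup of $C$ lies in $V$ by (1), and then in $D$ by (c). In particular, an element with finitely many $V$-conjugates lies in the icc group $V$, and so is trivial.

(3) By (c) there are $g_1,g_2,\ldots\in V$ normalizing $C$ such that the edges $e_j:=g_jC$ are distinct. Put $k_j:=g_js^{-1}$, $h_j:=k_jc_0k_j^{-1}$ and $C_j:=k_jCk_j^{-1}$. Since $C=k_jTk_j^{-1}$, the last assertion follows from (b). The group $\langle C,h_j\rangle$ lies in the amenable group $k_jVk_j^{-1}$, which is the stabilizer of the terminal vertex of $e_j$. No non-trivial power of $h_j$ fixes $e_j$, because $\langle c_0\rangle\cap T=\{1\}$. Let $Y_j$ be the half defined by $e_j$ that does not contain $o$. Then $h_j^m(X\setminus Y_j)\subseteq Y_j$ for all $m\neq0$, and the $Y_j$ are disjoint. By ping-pong, the $h_j$ freely generate a free group.

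(4) The fibers of the map have size $|C\cap gCg^{-1}|$, which is finite by (1). Suppose that $f'\notin V$. If $(c,c'),(c,c'')\in S$, then $c'c''^{-1}$ lies in the finite group $C\cap f'^{-1}Cf'$. Suppose that $f'\in V$. Then $fCf'\subseteq ff'A$, so $cg\in ff'A$ whenever $(c,c')\in S$. All such $c$ lie in one coset of the finite group $A\cap gAg^{-1}$.
\end{proof}

Let $\Lambda$ be a countable group, and write $x\in\mathbb{M}_d(\mathbb{C})\otimes L(\Lambda)$ as $\sum_\lambda\hat x(\lambda)\otimes v_\lambda$. The \emph{height} of $x$ is $\hgt_\Lambda(x):=\max_\lambda\|\hat x(\lambda)\|_2$. We call a bounded set $\mathcal{V}$ \emph{sparse} if for every $\varepsilon>0$ there is $n$ such that each $x\in\mathcal{V}$ is within $\varepsilon$ in $\|\cdot\|_2$ of an element with at most $n$ non-zero Fourier coefficients. Equivalently,
$$
\lim_{\kappa\to0}\ \sup_{x\in\mathcal{V}}\ \sum_{\lambda:\ \|\hat x(\lambda)\|_2\leq\kappa}\|\hat x(\lambda)\|_2^2=0 .
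$$
Finite sets are sparse. The product of two sparse sets is sparse: first truncate the left factor to $n$ coefficients, which multiplies its norm by at most $n$, and then truncate the right factor with error $\varepsilon/n$. On a sparse set of unitaries of a non-zero corner, the height is bounded away from zero.

The next lemma exploits the double role of $C$: it is an edge group, and it also conjugates $h_j$ within another edge group.

\begin{lemma}\label{L8}
Let $k\in\{1,2\}$ and $\M=\mathbb{M}_d(\mathbb{C})\otimes L(\Gamma^k)$. For $1\leq i\leq k$, write $\M=N_i\botimes L(\Gamma)$ by separating the $i$th copy of $\Gamma$. If $\pi:\Gamma\to\mathcal{U}(p\M p)$ is coarse over each $N_i$, then $\pi(V)$ is sparse.
\end{lemma}
\begin{proof}
We have $V=TCT$ by (b), and $T=sCs^{-1}$. So it suffices to show that $\pi(C)$ is sparse. By Lemma \ref{L7}(3), Theorem \ref{T3} applies in each coordinate to $C$ and to its conjugates.

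Fix $\varepsilon>0$. We make three choices in turn.
\begin{itemize}
\item Choose a finite $F\subset\Gamma$ such that $P:=P_{(FCF)^k}$ satisfies $\|\pi(c)-P\pi(c)\|_2\leq\varepsilon$ for all $c\in C$. Let $K\geq1$ bound $P$ for the operator norm.
\item Let $\Omega\subset\Gamma^k$ consist of the elements having some coordinate in $F^{-1}VF$. By Remark \ref{R6}(2) there is $j$ such that $b:=\pi(h_j)$ satisfies $\|P_\Omega b\|_2<\varepsilon/K$. Choose a finitely supported $b'$ with $P_\Omega b'=0$ and $\|b-b'\|_2\leq\varepsilon/K$.
\item Choose a finite $F'\subset\Gamma$ such that $P':=P_{(F'CF')^k}$ satisfies $K\|b'\|\,\|\pi(g)-P'\pi(g)\|_2\leq\varepsilon$ for all $g\in C_j$.
\end{itemize}
Let $\kappa>0$, and let $c\in C$ satisfy $ch_jc^{-1}\in C_j$. Put $w:=\pi(c)$ and $w':=wbw^*\in\pi(C_j)$. Let $y_0\in L^2(\M)$ be the part of the Fourier series of $w$ formed by the coefficients of norm at most $\kappa$. Put $x:=Pw$ and $y:=Py_0$. Then $\|y_0\|_2^2\leq\|y\|_2^2+\varepsilon^2$. Since $w=w'^*wb$,
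$$
\|y\|_2^2=\tau(y^*w)=\tau(w'^*wby^*).
$$
On the right, replace $w$ by $x$, then $b$ by $b'$, and then $w'$ by $P'w'$. Each replacement costs at most $\varepsilon$, so
\begin{equation}\label{Eq4}
\|y_0\|_2^2\leq\varepsilon^2+3\varepsilon+\|P'(xb'y^*)\|_2 .
\end{equation}

We estimate the last term. It splits into finitely many terms, whose number does not depend on $c$ or $\kappa$. In each of them, $x$ is restricted to a subset of $f_1C^kf_2$, $y$ to a subset of $f_3C^kf_4$, and $b'$ to one point $g_0\notin\Omega$, while $P'$ is replaced by the projection associated with a set $f_5C^kf_6$. Here $f_1,\dots,f_4\in F^k$. The product is a sum of terms located at the points
$$
f_1\,l\,g\,l'^{-1}f_3^{-1},\qquad l,l'\in C^k,\quad g:=f_2g_0f_4^{-1}.
$$
No coordinate of $g$ lies in $V$. The pairs $(l,l')$ for which this point lies in $f_5C^kf_6$ form a product $S_1\times\dots\times S_k$ of sets as in Lemma \ref{L7}(4). By the first assertion of Lemma \ref{L7}(4), the squared norm of our term is at most a constant times
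$$
\sum_{(l,l')\in S_1\times\dots\times S_k}\|\hat x(f_1lf_2)\|_2^2\,\|\hat y(f_3l'f_4)\|_2^2 .
$$
If every $S_i$ has fibers of bounded size over the first coordinate, this sum is at most a constant times $\kappa^2$. Otherwise, for some $i$, the $i$th coordinate of $l$ is confined to a finite set. The sum is then at most $\sum_\gamma\|E_{N_i}(u_\gamma^*w)\|_2^2$, where $\gamma$ runs over a fixed finite subset of the $i$th copy of $\Gamma$. This tends to $0$ as $c\to\infty$, by Remark \ref{R6}(1).

Thus \eqref{Eq4} gives $\|y_0\|_2^2\leq\varepsilon^2+4\varepsilon$ when $\kappa$ is small and $c$ lies outside a finite set. The quantity $\|y_0\|_2$ is the same for $c$ and $c^{-1}$, so by Lemma \ref{L7}(3) the condition $ch_jc^{-1}\in C_j$ may be dropped. Decreasing $\kappa$ takes care of the finitely many remaining $c$.
\end{proof}

The following lemma turns a lower bound on heights into a conjugacy.

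\begin{lemma}\label{L9}
Let $G$ and $\Lambda$ be countable groups with $G$ amenable. Let $\pi:G\to\mathcal{U}(p\mathbb{M}_d(L(\Lambda))p)$ be a homomorphism with $\inf_g\hgt_\Lambda(\pi(g))>0$. Assume that the scalars are the only elements of $p\mathbb{M}_d(L(\Lambda))p$ whose orbit under $\mathrm{Ad}\,\pi(G)$ is totally bounded in $\|\cdot\|_2$. Then $(\mathrm{Tr}\otimes\tau)(p)\leq1$. If $d=1$ and $p=1$, there is a unitary $w\in L(\Lambda)$ with $w^*\pi(G)w\subseteq\mathbb{T}\{v_\lambda\}_{\lambda\in\Lambda}$.
\end{lemma}
\begin{proof}
Let $\mathcal{B}$ be the unit ball of the column space $p\mathbb{M}_{d,1}(L(\Lambda))$ with $0$ removed. It is locally compact and second countable in the $\sigma$-weak topology. The group $G$ acts on it on the left and $\Lambda$ on the right. Put $\|\xi\|_2^2:=\tau(\xi^*\xi)$ and $\theta(\xi):=\sum_i|\tau(\xi_i)|^2$, so that
\begin{equation}\label{Eq5}
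\sum_\lambda\theta(\xi v_\lambda)=\|\xi\|_2^2\leq1 .
\end{equation}
Every $f\in C_c(\mathcal{B})$ is dominated by a finite linear combination of right translates of $\theta$. Hence $\sum_\lambda|f(\xi v_\lambda)|$ is bounded uniformly in $\xi$. Let $m$ be a left invariant mean on $G$, let $\pi(g)_i$ denote the columns of $\pi(g)$, and set $f(0):=0$. Then
$$
\nu(f):=\int\sum_{i,\lambda}f(\pi(g)_iv_\lambda)\,dm(g)
$$
defines a Radon measure on $\mathcal{B}$ that is invariant under $G$ and $\Lambda$. By \eqref{Eq5}, $\int\theta\,d\nu\leq d$. By the assumption on heights, some compact set $\{\theta\geq\delta\}$ with $\delta>0$ has positive measure. So $\mu:=\theta\,d\nu$ is a finite non-zero measure.

Let $E\subseteq\mathcal{B}$ be a $\Lambda$-invariant Borel set, let $g\in G$, and put $\theta'(\xi):=\theta(\pi(g)\xi)$. Then $\theta'$ also satisfies \eqref{Eq5}, and therefore
$$
\mu(\pi(g)E)=\int_E\theta'\,d\nu=\sum_\lambda\int_E\frac{\theta'(\xi)\theta(\xi v_\lambda)}{\|\xi\|_2^2}\,d\nu=\sum_\lambda\int_E\frac{\theta'(\xi v_\lambda^*)\theta(\xi)}{\|\xi\|_2^2}\,d\nu=\mu(E).
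$$
The pseudometric $\varrho(\xi,\eta):=\inf\{\|\xi-z\eta v_\lambda\|_2\mid z\in\mathbb{T},\ \lambda\in\Lambda\}$ is separable and $G$-invariant, and its balls are $\Lambda$-invariant Borel sets. By separability, there is $\xi\in\mathcal{B}$ such that every ball around $\xi$ has positive $\mu$-measure. Balls of a given radius around the points of $\pi(G)\xi$ have equal measure, so this orbit is totally bounded for $\varrho$.

The map $\eta\mapsto\eta\eta^*$ is Lipschitz from $\varrho$ to $\|\cdot\|_2$. Hence $\xi\xi^*$ has a totally bounded orbit under $\mathrm{Ad}\,\pi(G)$, and is a positive multiple of $p$. A multiple $w$ of $\xi$ then satisfies $ww^*=p$. Since $w^*w$ is a projection in $L(\Lambda)$, the first assertion follows.

Now let $d=1$ and $p=1$, so that $w$ is a unitary. Replacing $\pi$ by $w^*\pi(\cdot)w$, we may assume that $\pi(G)$ itself is totally bounded for $\varrho$. Fix $g_0\in G$, and choose $\lambda$ such that $y:=\pi(g_0)v_\lambda^*$ has non-zero trace. Given $0<\varepsilon<|\tau(y)|/4$, choose a finite $\varepsilon$-net $\mathcal{F}$ in $\pi(G)$ for $\varrho$. For each $g\in G$, the element
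$$
\pi(g)y\pi(g)^*=\pi(gg_0)v_\lambda^*\pi(g)^*
$$
is within $2\varepsilon$ of some $zxv_\kappa x'^*$ with $z\in\mathbb{T}$, $x,x'\in\mathcal{F}$ and $\kappa\in\Lambda$. Taking traces gives $|\tau(x'^*xv_\kappa)|\geq|\tau(y)|/2$, which confines $\kappa$ to a finite set. So the orbit of $y$ lies within $2\varepsilon$ of a compact set. As $\varepsilon$ is arbitrary, $y$ is a scalar, that is, $\pi(g_0)\in\mathbb{T}v_\lambda$.
\end{proof}

The last lemma constructs the twists.

\begin{lemma}\label{L10}
For each unitary $y\in L(D)$ there is an automorphism $\Theta_y$ of $L(\Gamma)$ that fixes $L(V)$ pointwise and sends $u_s$ to $u_sy$.
\end{lemma}
\begin{proof}
Since $y$ commutes with $L(C)$, the unitaries $u_g$, $g\in V$, and $u_sy$ satisfy the relations of $\Gamma$. They define a homomorphism $\vartheta:\Gamma\to\mathcal{U}(L(\Gamma))$. Let $g=g_0s^{\epsilon_1}g_1\cdots s^{\epsilon_n}g_n$ be a reduced word with $n\geq1$. Then $\vartheta(g)=x_0u_s^{\epsilon_1}x_1\cdots u_s^{\epsilon_n}x_n$ with $x_i\in L(V)$. If $(\epsilon_i,\epsilon_{i+1})=(1,-1)$, then $x_i=yu_{g_i}y^*$ with $g_i\notin C$, so $x_i\perp L(C)$. If $(\epsilon_i,\epsilon_{i+1})=(-1,1)$, then $x_i=u_{g_i}\perp L(T)$. By Britton's lemma, $\tau(\vartheta(g))=0$. Thus $\vartheta$ extends to a trace preserving endomorphism $\Theta_y$, whose inverse is $\Theta_{y^*}$.
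\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
By Lemma \ref{L7}(2), $M:=L(\Gamma)$ is a type II$_1$ factor. The same lemma shows that only the scalars have a totally bounded orbit under $\{\mathrm{Ad}\,u_g\}_{g\in V}$, because Fourier coefficients tend to zero uniformly on a totally bounded subset of $\ell^2(\Gamma)$.

Use $\Phi$ to identify $M$ with $L(\Lambda)$; in particular $\Lambda$ is countable. Define $\Delta:M\to M\botimes M$ by $\Delta(v_\lambda)=v_\lambda\otimes v_\lambda$. The unitary $v_\lambda\otimes v_\kappa\mapsto v_\kappa\otimes v_{\kappa^{-1}\lambda}$ identifies the $\Delta(M)$-$(M\otimes1)$-bimodule $L^2(M\botimes M)$ with the coarse bimodule. So $g\mapsto\Delta(u_g)$ is coarse over $M\otimes1$, and by symmetry over $1\otimes M$. By Lemma \ref{L8}, the set $\{\Delta(u_g)\}_{g\in V}$ is sparse with respect to $\Gamma\times\Gamma$. For $x\in M$ and $\gamma,\gamma'\in\Gamma$, the Cauchy--Schwarz inequality gives
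$$
|\langle\Delta(x),u_\gamma\otimes u_{\gamma'}\rangle|=\Big|\sum_\lambda\langle x,v_\lambda\rangle\langle v_\lambda,u_\gamma\rangle\langle v_\lambda,u_{\gamma'}\rangle\Big|\leq\hgt_\Lambda(x).
$$
Hence $\inf_{g\in V}\hgt_\Lambda(u_g)>0$, and Lemma \ref{L9} applies. After replacing $v_\lambda$ by $wv_\lambda w^*$, we have $u_g\in\mathbb{T}v_{\delta_0(g)}$ for all $g\in V$, where $\delta_0:V\to\Lambda$ is a homomorphism.

It remains to treat the stable letter. We have $u_{\phi(c)}u_su_c^*=u_s$ for $c\in C$. So the square summable function $\lambda\mapsto|\langle u_s,v_\lambda\rangle|$ is invariant under the action $\lambda\mapsto\delta_0(\phi(c))\lambda\delta_0(c)^{-1}$ of $C$. Choose $\lambda$ in its support. The stabilizer $C_0$ of $\lambda$ has finite index in $C$. The unitary $y:=u_s^*v_\lambda$ satisfies
$$
u_cyu_c^*=u_s^*u_{\phi(c)}v_\lambda u_c^*\in\mathbb{T}y,\qquad c\in C_0 .
$$
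Therefore the Fourier support of $y$ in $\Gamma$ consists of elements with finitely many $C_0$-conjugates, and $y\in L(D)$ by Lemma \ref{L7}(2). Now $\Theta_y(u_s)=v_\lambda$, and $\Theta_y(u_g)=u_g$ for $g\in V$. It follows that $\Theta_y(u_g)=\chi(g)v_{\delta(g)}$ for all $g\in\Gamma$, with a character $\chi$ and a homomorphism $\delta:\Gamma\to\Lambda$. The elements $\Theta_y(u_g)$ form an orthonormal basis of $L^2(M)$, so $\delta$ is bijective.

Finally, let $\Psi:M\to p\mathbb{M}_d(M)p$ be an isomorphism. The homomorphism $g\mapsto\Psi(u_g)$ is coarse over $\mathbb{M}_d(\mathbb{C})$, because every normal module over $M\otimes\mathbb{M}_d(\mathbb{C})^{\mathrm{op}}$ embeds into a multiple of the standard one. Lemma \ref{L8} with $k=1$ and Lemma \ref{L9} with $G=V$ and $\Lambda=\Gamma$ give $(\mathrm{Tr}\otimes\tau)(p)\leq1$. So the fundamental group of $M$ is a subgroup of $\mathbb{R}_+^*$ contained in $(0,1]$, and is trivial.
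\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
(1) Take $V=\langle a,t\mid tat^{-1}=a^q\rangle=\mathbb{Z}[1/q]\rtimes\langle t\rangle$, $C=\langle a\rangle$, $\phi(a)=t$ and $c_0=a$. Then $\Gamma=\mathrm{BG}_q$, the group $V$ is icc, and (a)--(c) hold with $D=A=\mathbb{Z}[1/q]$. The groups are distinguished by their abelianizations $\mathbb{Z}\oplus\mathbb{Z}/(q-1)\mathbb{Z}$.

(2) Given a countable amenable group $H$, let $Q$ be the direct sum of countably many copies of $(H\times\mathbb{Z})\wr\mathbb{Z}$. It is amenable and icc, and contains $H$ and $\mathbb{Z}$. Take $V=Q\wr Q$, with $T=Q$ and $C=A=\bigoplus_QQ$. Then $C\cong T$, and we let $\phi$ be any isomorphism. Condition (a) holds because a non-empty finite subset of $Q$ has a finite stabilizer, and (b) is clear. An element outside $A$ moves every coordinate copy of $Q$, so it commutes with no finite index subgroup of $A$. Since $A$ is icc, $V$ is icc and (c) holds with $D=\{1\}$. The last assertion follows because there are continuum many finitely generated amenable groups, while a countable group contains only countably many of them.
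\end{proof}

\section{Concluding Remarks}

The proof of Theorem \ref{T3} needs many amenable groups containing $\Sigma$. It says nothing when there are only two, since these might fix the two ends of an axis. If $\Gamma$ is free and $N=\mathbb{C}$, two do suffice, by the solution of the Peterson--Thom conjecture \cite{Hay,BeC,BoC}. That solution uses random matrices, and we do not know how far it extends.

\begin{question}
Suppose that $\Gamma$ acts acylindrically on a tree with amenable vertex stabilizers. Does the conclusion of Theorem \ref{T3} hold when $G$ is a non-amenable amalgamated free product of two amenable groups over $\Sigma$?
\end{question}

We have not treated type III algebras. For free product actions on tracial algebras, as in \cite[section 4]{Ue}, Theorem \ref{T3} locates the acting group inside the crossed product without any equivariance assumption. In the next statement the free components are copies of the amenable type II$_1$ factor when the groups $B_j$ are icc.

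\begin{proposition}
Let $\Sigma$ be a countable amenable group acting on countable amenable groups $B_1,B_2,\ldots$, each of which has an element of infinite order. Put $M:=(\bigstar_{j\geq1}L(B_j))\rtimes\Sigma$, and let $M'\supseteq L(\Sigma')$ be another inclusion of this kind. Then every $*$-isomorphism $\Phi:M\to M'$ satisfies $\Phi(L(\Sigma))\preceq_{M'}L(\Sigma')$ and $L(\Sigma')\preceq_{M'}\Phi(L(\Sigma))$.
\end{proposition}
\begin{proof}
The group $(\bigstar_jB_j)\rtimes\Sigma$ is the amalgam of the amenable groups $B_j\rtimes\Sigma$ over $\Sigma$. So it acts on a tree with amenable vertex stabilizers and with edge stabilizers conjugate to $\Sigma$. Elements $h_j\in B_j$ of infinite order show that $\Sigma$ is branching. Apply Theorem \ref{T3} with $N=\mathbb{C}$ to $\Phi$ and to $\Phi^{-1}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ad} S.~Adams, Indecomposability of equivalence relations generated by word hyperbolic groups, Topology 33 (1994).
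\bibitem{AO} C.~Akemann and P.~Ostrand, Computing norms in group C$^*$-algebras, Amer. J. Math. 98 (1976).
\bibitem{BeC} S.~Belinschi and M.~Capitaine, Strong convergence of tensor products of independent G.U.E. matrices, arXiv:2205.07695.
\bibitem{BV} M.~Berbec and S.~Vaes, W$^*$-superrigidity for group von Neumann algebras of left-right wreath products, Proc. Lond. Math. Soc. 108 (2014).
\bibitem{BoC} C.~Bordenave and B.~Collins, Norm of matrix-valued polynomials in random unitaries and permutations, arXiv:2304.05714.
\bibitem{BC} R.~Boutonnet and A.~Carderi, Maximal amenable von Neumann subalgebras arising from maximal amenable subgroups, Geom. Funct. Anal. 25 (2015).
\bibitem{CH} I.~Chifan and C.~Houdayer, Bass--Serre rigidity results in von Neumann algebras, Duke Math. J. 153 (2010).
\bibitem{CI} I.~Chifan and A.~Ioana, Amalgamated free product rigidity for group von Neumann algebras, Adv. Math. 329 (2018).
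\bibitem{CIOS} I.~Chifan, A.~Ioana, D.~Osin and B.~Sun, Wreath-like products of groups and their von Neumann algebras I: W$^*$-superrigidity, Ann. of Math. 198 (2023).
\bibitem{Co} A.~Connes, Classification of injective factors, Ann. of Math. 104 (1976).
\bibitem{Dy} K.~Dykema, Interpolated free group factors, Pacific J. Math. 163 (1994).
\bibitem{GPX} A.~Gonz\'alez-P\'erez, J.~Parcet and R.~Xia, Noncommutative Cotlar identities for groups acting on tree-like structures, arXiv:2209.05298.
\bibitem{Ha} U.~Haagerup, The standard form of von Neumann algebras, Math. Scand. 37 (1975).
\bibitem{Hay} B.~Hayes, A random matrix approach to the Peterson--Thom conjecture, Indiana Univ. Math. J. 71 (2022).
\bibitem{HH} C.~Horbez and J.~Huang, Measure equivalence rigidity among the Higman groups, arXiv:2206.00884.
\bibitem{HU} C.~Houdayer and Y.~Ueda, Rigidity of free product von Neumann algebras, Compos. Math. 152 (2016).
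\bibitem{IPP} A.~Ioana, J.~Peterson and S.~Popa, Amalgamated free products of weakly rigid factors and calculation of their symmetry groups, Acta Math. 200 (2008).
\bibitem{IPV} A.~Ioana, S.~Popa and S.~Vaes, A class of superrigid group von Neumann algebras, Ann. of Math. 178 (2013).
\bibitem{KV} A.~Krogager and S.~Vaes, A class of II$_1$ factors with exactly two group measure space decompositions, J. Math. Pures Appl. 108 (2017).
\bibitem{MV} N.~Meesschaert and S.~Vaes, Partial classification of the Baumslag--Solitar group von Neumann algebras, Doc. Math. 19 (2014).
\bibitem{MR} T.~Mei and \'E.~Ricard, Free Hilbert transforms, Duke Math. J. 166 (2017).
\bibitem{NS} S.~Neshveyev and E.~St{\o}rmer, Ergodic theory and maximal abelian subalgebras of the hyperfinite factor, J. Funct. Anal. 195 (2002).
\bibitem{OAI} OpenAI, An isomorphism of the free group factors, preprint, 2026.
\bibitem{Oz} N.~Ozawa, A Kurosh-type theorem for type II$_1$ factors, Int. Math. Res. Not. (2006).
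\bibitem{Pe} J.~Peterson, $L^2$-rigidity in von Neumann algebras, Invent. Math. 175 (2009).
\bibitem{Po} S.~Popa, Strong rigidity of II$_1$ factors arising from malleable actions of $w$-rigid groups, I, Invent. Math. 165 (2006).
\bibitem{PS} T.~Pytlik and R.~Szwarc, An analytic family of uniformly bounded representations of free groups, Acta Math. 157 (1986).
\bibitem{Se} J.-P.~Serre, Trees, Springer, 1980.
\bibitem{Ue} Y.~Ueda, A free product pair rigidity result in von Neumann algebras, J. Noncommut. Geom. 13 (2019).
\bibitem{Va} S.~Vaes, One-cohomology and the uniqueness of the group measure space decomposition of a II$_1$ factor, Math. Ann. 355 (2013); arXiv:1012.5377.
\end{thebibliography}

\end{document}
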